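\documentclass[oneside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{known}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Problem}[thm]{Problem}
\renewcommand{\labelenumi}{\textnormal{(\roman{enumi})}}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathsf K}
\newcommand{\lxr}{\longrightarrow}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
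\DeclareMathOperator{\Coker}{\mathsf{Coker}}
\DeclareMathOperator{\Proj}{\mathsf{Proj}}
\DeclareMathOperator{\edim}{\mathsf{edim}}
\DeclareMathOperator{\gr}{\mathsf{gr}}

\begin{document}

\title[Finite and countable Cohen-Macaulay type]{Local rings of finite and countable Cohen-Macaulay type in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the 1980s, the only known singularities of finite Cohen-Macaulay type in dimension at least three have been the simple hypersurfaces and two threefolds found by Auslander and Reiten. We prove that there are no others. More precisely, a Cohen-Macaulay local ring of finite type and dimension at least four is a hypersurface, whatever its characteristic and residue field. In dimension three, a complete ring of finite type with algebraically closed residue field is a hypersurface, a cubic scroll or a second Veronese ring. The same conclusions hold for complete rings of countable type with uncountable residue field. Over the complex numbers, this classifies finite and countable type in all dimensions at least three, and answers a question of Huneke and Leuschke in these dimensions.
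\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

A Cohen-Macaulay local ring is of \emph{finite} (respectively, \emph{countable}) \emph{Cohen-Macaulay type} if it has finitely (respectively, at most countably) many isomorphism classes of indecomposable maximal Cohen-Macaulay modules. Psaroudakis and Rump \cite{PR} characterised finite type, for orders of any dimension, by the splitting of accessible big Cohen-Macaulay modules. They ended by asking for the finite Auslander-Reiten quivers in dimension three and beyond. For commutative rings this amounts to one of the oldest problems of the subject: \emph{which rings are of finite type?}

Over an algebraically closed field of characteristic zero, the answer is classical in dimension at most two, see \cite{LW}. In higher dimension the basic result is the following. Part (i) is due to Herzog \cite{He}, Buchweitz-Greuel-Schreyer \cite{BGS} and Kn\"orrer \cite{Kn}, and part (ii) to Auslander-Reiten \cite{AR}.

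\begin{known}
Let $k$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item A singular complete Gorenstein local $k$-algebra with residue field $k$ is of finite type if and only if it is a simple hypersurface singularity.
\item The following non-Gorenstein rings of dimension three are of finite type:
\begin{equation}\label{two}
k[[x_1,\dots,x_5]]\Big/I_2\begin{pmatrix}x_1&x_2&x_4\\x_2&x_3&x_5\end{pmatrix},
\qquad k[[x^2,y^2,z^2,xy,xz,yz]].
\end{equation}
\end{enumerate}
\end{known}

Whether the rings \eqref{two} are the only non-Gorenstein examples of dimension at least three is a long-standing question, see Schreyer's survey \cite{Sc} and \cite[Chapter~16]{LW}. Auslander and Reiten showed that they are the only ones among quotient singularities and scrolls. Eisenbud and Herzog \cite{EHe} showed the same among standard graded rings.

For countable type, the hypersurfaces were determined in \cite{BGS}. Standard graded rings were studied by Stone \cite{St}, and the reduced ones were classified by Faenzi and Pons-Llopis \cite{FP}. Huneke and Leuschke \cite{HL2} asked whether a complete isolated singularity of countable type must be of finite type.

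Our main results need no grading, and they allow positive and mixed characteristic. Regular rings count as hypersurfaces.

\begin{thmA}
Let $R$ be a Cohen-Macaulay local ring of dimension at least four. Assume that one of the following holds:
\begin{enumerate}
\item $R$ is of finite type.
\item $R$ is complete and of countable type, and its residue field is uncountable.
\end{enumerate}
Then $R$ is a hypersurface of multiplicity at most two.
\end{thmA}

\begin{thmB}
Let $R$ be a complete Cohen-Macaulay local ring of dimension three with algebraically closed residue field $k$. Assume that $R$ is of finite type, or that $R$ is of countable type and $k$ is uncountable. Then one of the following holds:
\begin{enumerate}
\item $R$ is a hypersurface of multiplicity at most two.
\item $R\cong Q/I_2\left(\begin{smallmatrix}x_1&x_2&x_4\\x_2&x_3&x_5\end{smallmatrix}\right)$, where $x_1,\dots,x_5$ is a regular system of parameters of a regular local ring $Q$.
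\item $R$ is the even part of a $\mathbb Z/2$-graded regular local ring of dimension three whose maximal ideal is generated by odd elements.
\end{enumerate}
If $R$ contains a field, then \textnormal{(ii)} and \textnormal{(iii)} are the rings \eqref{two}.
\end{thmB}

Combined with the known results on hypersurfaces, these theorems give complete lists in characteristic zero (Corollaries~\ref{finite} and~\ref{countable}).

The proofs rest on one observation. When there are few maximal Cohen-Macaulay modules, a member of a family can be chosen in general position with respect to all of them at once. It is then in general position with respect to \emph{its own syzygies}.

We first apply this to a family of curves, keeping track of the maps which factor through free modules. This shows that a general anticanonical divisor $T$ of a non-Gorenstein $R$ is a hypersurface of multiplicity two. We then apply it to the family of these divisors. This forces the normal module of $T$ to have a large Bass number, which turns out to be impossible when $\dim R\ge4$. When $\dim R=3$, the tangent cone of $T$ must be a cone over a smooth conic, and this leads to the tangent cone of $R$.

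Several ingredients have precedents. Syzygies of modules on linear sections are used in the graded setting in \cite{EHe,FP}. The study of a singularity through a general anticanonical divisor is Reid's ``general elephant'' \cite{Re}. In the last step we lift bundles from an exceptional divisor, as Kahn \cite{Ka} did for surfaces. The bundles are extensions of line bundles on scrolls, of the kind used in \cite{AR,FP}.

Section~\ref{prelim} collects standard facts and the general position lemma. Section~\ref{anticanonical} treats the anticanonical divisor, and Section~\ref{normal} its normal module and Theorem~A. Theorem~B is proved in Section~\ref{three}, and the classifications are deduced in Section~\ref{classification}.

\subsection*{Conventions and Notation}
Rings are commutative and noetherian. Throughout, $(R,\m,k)$ is a Cohen-Macaulay local ring of dimension $d$, and $\CM(R)$ is the category of finitely generated maximal Cohen-Macaulay modules. We write $\mu$, $e$ and $\edim$ for the minimal number of generators, the multiplicity and the embedding dimension. Minimal syzygies are denoted by $\Omega^n$, Koszul complexes by $\K(-;-)$, and associated graded objects for the maximal ideal by $\gr$. A complex is \emph{acyclic} if its homology vanishes in positive degrees. We use freely that a module of depth at least two is the module of sections of its sheaf on the punctured spectrum.

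\section{Preliminaries}\label{prelim}

\subsection{Rings with Few Cohen-Macaulay Modules}

\begin{defn}
We say that $R$ has \textbf{few Cohen-Macaulay modules} if $R$ is excellent, has a canonical module $\omega$, and is either of finite type with $k$ infinite, or of countable type with $k$ uncountable.
\end{defn}

In both cases $\CM(R)$ has fewer than $|k|$ indecomposables. We need the following results of Auslander and Huneke-Leuschke.

\begin{thm}[\cite{Au,HL1,HL2}]\label{HL}
\leavevmode
\begin{enumerate}
\item A ring of finite type has at most an isolated singularity.
\item If $R$ is excellent and of countable type, and $k$ is uncountable, then the singular locus of $R$ has dimension at most one.
\item If $R$ has a canonical module and is of countable type, then every localisation $R_\p$ is of countable type.
\end{enumerate}
\end{thm}

Thus, if $R$ has few Cohen-Macaulay modules and $d\ge3$, then $R$ is a normal domain. We regard $\omega$ as a fractional ideal and put $\omega^{-1}=(R:\omega)=\Hom_R(\omega,R)$. Moreover, if $\p\ne\m$ is a singular prime, then $R_\p$ has dimension $d-1$ and again has few Cohen-Macaulay modules.

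\subsection{Multiplicities}\label{mult}
Assume that $k$ is infinite. For $Y\in\CM(R)$, reduction modulo a minimal reduction of $\m$ gives
\begin{equation}\label{bounds}
\mu(Y)\le e(Y),\qquad \dim_k\Ext^d_R(k,Y)\le e(Y).
\end{equation}
If $\m^2\subset\q$ for a minimal reduction $\q$ of $\m$, then $e(R)=\edim R-d+1$, and $R$ is said to have \emph{minimal multiplicity}. In this case $\m^2=\q\m$ and $\gr R$ is Cohen-Macaulay \cite{Sa}. If in addition $R$ is singular, then $\mu(\omega)=\edim R-d$.

Let $T$ be a hypersurface of dimension $n\ge1$ and multiplicity two, with residue field $k$. The minimal resolution of $k$ contains the Koszul complex as a termwise split subcomplex and has Poincar\'e series $(1+z)^n/(1-z)$, see \cite{Tate}. Hence $\Omega^n_Tk$ has $2^n$ generators and is locally free of rank $2^{n-1}$ on the punctured spectrum. So $\mu(\Omega_T^nk)=e(\Omega^n_Tk)$, and \eqref{bounds} shows that $\Omega^n_Tk$ has no non-zero free summand.

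\subsection{Families and Their General Fibres}
Let $k$ be infinite, let $u=u_1,\dots,u_c$ be indeterminates, and put $A=R[u][1/g]$ for some $g\in R[u]\setminus\m R[u]$. A \emph{family} is a finitely generated $A$-module.

A statement holds for \emph{general} $\lambda\in R^c$ if it holds whenever the class of $\lambda$ in $k^c$ avoids a certain set of fewer than $|k|$ hypersurfaces. Such $\lambda$ exist, and finitely many statements of this kind can be imposed together. We always require that $g(\lambda)$ be a unit, and we write $\pi=u-\lambda$. Thus $A/\pi A=R$.

\begin{lem}\label{general}
Let $\X$ be a family.
\begin{enumerate}
\item For general $\lambda$, the complex $\K(\pi;\X)$ is acyclic.
\item Assume that $R$ has few Cohen-Macaulay modules. Let $\PP$ be a subfunctor of the functor $\Hom_R(-,\X)$ from $\CM(R)^{\mathrm{op}}$ to $A$-modules. For general $\lambda$, the following hold for all $Y\in\CM(R)$ simultaneously: the complex $\K(\pi;\PP(Y))$ is acyclic, and every $f\in\PP(Y)$ with $f(Y)\subset\pi\X$ belongs to $\pi\PP(Y)$.
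\end{enumerate}
\end{lem}

\begin{proof}
(i) The module $\bigoplus_j\m^j\X/\m^{j+1}\X$ is finitely generated over a $k[u]$-algebra of finite type. By generic freeness, it is flat over $k[u]$ away from one hypersurface. Take $\lambda$ off this hypersurface.

The Koszul homology is a module over $A/\pi A=R$, so we may localise at $(\m,\pi)$. By flatness and induction on $j$, the complex $\K(\pi;\X/\m^j\X)$ is acyclic for all $j$. So a cycle of positive degree in $\K(\pi;\X)$ is a boundary modulo every power of $\m$. By Krull's intersection theorem, it is a boundary.

(ii) A surjection $R^a\to Y$ embeds $\PP(Y)$ in $\X^a$. Apply (i) to the families $\PP(Y)$ and $\X^a/\PP(Y)$. The vanishing of the first Koszul homology of the latter gives $\PP(Y)\cap\pi\X^a=\pi\PP(Y)$. Thus both assertions hold for $Y$ away from one hypersurface. They are compatible with finite direct sums, and there are fewer than $|k|$ indecomposables.
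\end{proof}

\section{The general anticanonical divisor}\label{anticanonical}

In this section and the next, $R$ has few Cohen-Macaulay modules and $d\ge3$, until we reach the proof of Theorem~A.

\begin{thm}\label{key}
\leavevmode
\begin{enumerate}
\item $R$ has minimal multiplicity.
\item For every $s\in\omega^{-1}$ outside a finite union of proper submodules, there are $x_1,\dots,x_{d-1}\in\m$ such that $\m^2\subset s\omega+(x_1,\dots,x_{d-1})$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $c=d-1\ge2$. Choose a minimal reduction $(x_1,\dots,x_c,t)$ of $\m$ and write $x=x_1,\dots,x_c$.

\emph{Step 1: a family of curves.} Since $x,t$ is a regular sequence, we have
\[
D:=R[x_1/t,\dots,x_c/t]\cong R[u]/(x_1-tu_1,\dots,x_c-tu_c).
\]
The ideal $\p=\m D$ is prime with $D/\p=k[u]$. It is the radical of $tD$, so it has height one. Let $B$ be the normalisation of $D$, which is finite over $D$. Since $\m$ is integral over $(x,t)$, we have $\m B=tB$. Since $R$ is normal, we have $B[1/t]=D[1/t]=R[1/t]$.

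The ring $B_\p$ is a semilocal principal ideal domain. For each of its finitely many valuations, the elements of $\omega^{-1}$ whose value is not minimal form a proper submodule. Let $s$ lie outside these submodules, so that $\omega^{-1}B_\p=sB_\p$. Such elements exist because $k$ is infinite. In the same way, choose $w_0\in\omega$ with $\omega B_\p=w_0B_\p$. After inverting a suitable $g\in R[u]\setminus\m R[u]$ in $D$ and $B$, we have
\[
\omega^{-1}B=sB,\qquad\omega B=w_0B,
\]
and $B$ is a family.

For $L\in\{R,\omega\}$ and $Y\in\CM(R)$, let $\PP_L(Y)$ be the $B$-submodule of $\Hom_R(Y,B)$ generated by the maps which factor through $L$. This defines a subfunctor, and
\[
\PP_L(R)=B,\qquad \PP_L(\omega)=B\varphi_L,
\]
where $\varphi_R\colon\omega\to B$ is multiplication by $s$ and $\varphi_\omega\colon\omega\to B$ is multiplication by $1/w_0$.

Choose $\lambda$ such that Lemma~\ref{general}(ii) holds for both functors and Lemma~\ref{general}(i) holds for $B/tB$. Replacing $x_i$ by $x_i-\lambda_it$, we may assume that $\lambda=0$. Put
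\[
C=D/uD=R/xR,\qquad V=B/uB.
\]
Then $V$ is finite over $C$ and $V[1/t]=C[1/t]$. The element $t$ is regular on $C$. It is regular on $V$ because $\K(u;B/tB)$ is acyclic. Hence
\[
C\subset V\subset C[1/t],\qquad \m V=tV,
\]
and $V$ is a Cohen-Macaulay $R$-module of dimension one.

\emph{Step 2: a resolution of $V$.} We construct, following Auslander-Buchweitz \cite{AB}, an exact sequence
\begin{equation}\label{res}
0\lxr E_c\xrightarrow{\ \partial_c\ }\cdots\xrightarrow{\ \partial_2\ }E_1\xrightarrow{\ \partial_1\ }E_0\lxr V\lxr0
\end{equation}
with $E_0$ free, $E_1\in\CM(R)$, and $E_j=\omega^{b_j}$ for $j\ge2$.

Take an exact sequence $0\to Y\to F_{c-1}\to\cdots\to F_0\to\Ext^c_R(V,\omega)\to0$ with the $F_j$ finitely generated free. Then $Y\in\CM(R)$. Applying $(-)^\vee=\Hom_R(-,\omega)$ gives an exact sequence
\[
0\to F_0^\vee\to\cdots\to F_{c-1}^\vee\to Y^\vee\to V\to0.
\]
Choose a surjection $E_0\to Y^\vee$ with $E_0$ finitely generated free. Let $E_1$ be the pullback of $E_0$ and $F_{c-1}^\vee$ over $Y^\vee$, and let $E_j=F_{c-j}^\vee$ for $j\ge2$. This gives \eqref{res}.

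After splitting off trivial complexes $\omega\xrightarrow{=}\omega$, we may assume that every composite $\omega\to E_j\xrightarrow{\partial_j}E_{j-1}\to\omega$ with $j\ge2$ is multiplication by an element of $\m$. Put $\epsilon_R=2$ and $\epsilon_\omega=1$. We claim that
\begin{equation}\label{gain}
\PP_L(E_{j-1})\circ\partial_j\subset t\,\PP_L(E_j)\qquad\text{for }j>\epsilon_L.
\end{equation}
Indeed, $\m B=tB$, and $\partial_j$ is a matrix over $\m$ when $j\ge3$. For $j=2$ and $L=\omega$, every composite $E_2\to E_1\to\omega$ is a row over $\m$.

\emph{Step 3: comparison with the Koszul complex.} Fix $L$ and drop it from the notation. We regard $\K_j(u;\PP(Y))$ as a submodule of $\Hom_R(Y,\K_j(u;B))$. We claim that $\mathrm{id}_V$ lifts to a chain map $f\colon E\to\K(u;B)$ with
\[
f_j\in t^{\max(0,\,j-\epsilon)}\,\K_j(u;\PP(E_j)).
\]
Any lift $f_0$ will do, since $\PP(R)=B$. The map $f_0\partial_1\in\PP(E_1)$ has image in $uB$, so it lies in $u\PP(E_1)$ by Lemma~\ref{general}(ii). This gives $f_1$. Note that $E_1$ depends on $\lambda$; this is the place where $\lambda$ has to be general for all modules at once.

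For $j\ge2$, the map $f_{j-1}\partial_j$ is a cycle in the acyclic complex $\K(u;\PP(E_j))$. By induction and \eqref{gain}, it is divisible by $t^{\max(0,j-\epsilon)}$. The quotient is again a cycle, because $B$ is a domain, and hence is a boundary. This gives $f_j$ and proves the claim.

Next, lift the inclusion $C\subset V$ to a chain map $\gamma\colon\K(x;R)\to E$. Since $x_i=tu_i$, multiplication by $t^j$ in degree $j$ is a chain map $\K(x;R)\to\K(u;B)$ which lifts the same inclusion. It is homotopic to $f\gamma$, as the source is free and the target is acyclic. In the top degree this gives
\[
f_c\gamma_c(1)\equiv t^c\pmod{xB}.
\]
Write $\gamma_c(1)=(w_i)_i\in\omega^{b_c}$ and $f_c=t^{c-\epsilon}(\beta_i\varphi)_i$ with $\beta_i\in B$. Let $\bar\varphi\colon\omega/x\omega\to V$ be induced by $\varphi$. Since $xB\subset uB$ and $t$ is regular on $V$, we obtain
\begin{equation}\label{identity}
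t^{\epsilon}=\sum_i\beta_i\,\bar\varphi(w_i)\qquad\text{in }V.
\end{equation}

\emph{Step 4: conclusion.} Let $J$ be the image of the composite
\[
\Ext^c_R(V,\omega)\lxr\Ext^c_R(C,\omega)=\omega/x\omega\xrightarrow{\ \bar\varphi\ }V.
\]
This is a $C$-linear map of $V$-modules. It is $V$-linear, because $V\subset C[1/t]$ and $t$ is regular on the target. So $J$ is an ideal of $V$.

The complex $E^\vee$ computes $\Ext_R(V,\omega)$, and the class of the $i$-th projection $E_c\to\omega$ restricts to the class of $w_i$ in $\omega/x\omega$. Hence $\bar\varphi(w_i)\in J$, and \eqref{identity} yields
\begin{equation}\label{conductor}
t^{\epsilon}V\subset J\subset\bar\varphi(\omega/x\omega).
\end{equation}
For $L=R$ this gives $\m^2C\subset t^2V\subset(s\omega)C$, which is (ii).

Now let $L=\omega$. Since $B[1/t]$ is a localisation of $R$ and $\omega B=w_0B$, the map $\varphi$ induces an isomorphism $\omega\otimes_RB[1/t]\to B[1/t]$. Hence $\bar\varphi$ becomes bijective after inverting $t$, and so it is injective. Its image $I\subset V$ is therefore a canonical module of $C$, whence $(I:I)=C$. By \eqref{conductor} we have $tV\cdot I\subset tV\subset I$. Thus $tV\subset C$, and $\m^2C\subset t^2V\subset tC$. So $\m^2\subset(x,t)$, which is (i).
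\end{proof}

By a \emph{general} element of a module we mean a combination of fixed generators with general coefficients $\lambda$.

\begin{cor}\label{elephant}
If $R$ is Gorenstein, then it is a hypersurface of multiplicity at most two. Otherwise, for general $s\in\omega^{-1}$, the ring $T=R/s\omega$ is a hypersurface of dimension $d-1$ and multiplicity two, and $s\omega\cap\m^2=\m s\omega$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{key}(i) and subsection~\ref{mult}. If $R$ is not Gorenstein, then $s\omega\subset\m$, and $T$ is Gorenstein of dimension $d-1$ by \cite[Proposition~3.3.18]{BH}. By Theorem~\ref{key}(ii), the ring $T/xT$ is artinian and Gorenstein, and its maximal ideal has square zero. So it has length at most two. Hence $e(T)\le2$ and $\edim T\le d$.

On the other hand, $\edim T\ge\edim R-\mu(\omega)=d$, with equality only if $s\omega\cap\m^2=\m s\omega$. The assertions follow.
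\end{proof}

\section{The normal module}\label{normal}

We now apply Lemma~\ref{general} to families of divisors. Let $L\in\{R,\omega\}$, and let $s_1,\dots,s_l\in L^{-1}$ be non-zero elements with $s_iL\subset\m$. Put
\[
\mathcal T=R[u_1,\dots,u_l]\Big/\Big(\sum_iu_is_i\Big)L[u].
\]
For general $\lambda\in R^l$, we write
\[
s=\sum_i\lambda_is_i\neq0,\qquad T=\mathcal T/\pi\mathcal T=R/sL,\qquad N=L^{-1}/Rs.
\]
Multiplication induces a pairing $N\times L\to T$. It embeds $N$ in $\Hom_R(L,T)$, because $(sL:L)=Rs$.

\begin{prop}\label{rigid}
Let $\X$ be a finitely generated $\mathcal T$-module such that $X=\X/\pi\X$ lies in $\CM(T)$ for general $\lambda$. Then, for general $\lambda$ and each $i$, there are finitely many $\xi_j\in X$ and $\alpha_j\in\Hom_T(X,N)$ such that
\[
(s_iw)\,y=\sum_j\big(\alpha_j(y)w\big)\,\xi_j\qquad\text{for all }w\in L,\ y\in X.
\]
\end{prop}

\begin{proof}
Let $\PP(Y)\subset\Hom_R(Y,\X)$ consist of the maps which factor through a finitely generated free $R$-module, and choose $\lambda$ as in Lemma~\ref{general}. Take an exact sequence $0\to Y\to F\to X\to0$ with $F$ finitely generated and free over $R$. Then $Y\in\CM(R)$.

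Lift $F\to X$ to $\rho\colon F\to\X$. The restriction $\rho|_Y$ lies in $\PP(Y)$ and has image in $\pi\X$. Hence $\rho|_Y=\sum_i\pi_ih_i$ with $h_i\in\PP(Y)$.

Let $w\in L$ and $y\in F$. Then $swy\in Y$, and $(s+\sum_i\pi_is_i)w$ annihilates $\X$. Therefore
\[
\sum_i\pi_ih_i(swy)=sw\rho(y)=-\sum_i\pi_is_iw\rho(y).
\]
Since $\K(\pi;\X)$ is acyclic, we infer that
\begin{equation}\label{derivative}
s_iw\rho(y)\equiv-h_i(swy)\pmod{\pi\X}.
\end{equation}

Modulo $\pi\X$, write $h_i=\sum_j\phi_j(-)\xi_j$ with $\phi_j\in\Hom_R(Y,R)$ and $\xi_j\in X$. As $X$ is a torsion $R$-module, $\phi_j$ extends uniquely to a map from $F$ to the fraction field of $R$. Since $sLF\subset Y$, the map $-s\phi_j$ sends $F$ into $L^{-1}$. It sends $Y$ into $Rs$, so it induces a map $\alpha_j\colon X\to N$. Now \eqref{derivative} is the required identity.
\end{proof}

Assume now that $R$ is not Gorenstein, and take $L=\omega$ with $s_1,\dots,s_l$ generating $\omega^{-1}$. Then $T$ is the hypersurface of Corollary~\ref{elephant}, and we call $N=\omega^{-1}/Rs$ its \emph{normal module}.

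By the depth lemma, $N$ satisfies Serre's condition $(S_2)$ over $T$, so it is a reflexive $T$-module. It is free of rank one at each prime of $T$ where $R$ is Gorenstein. This includes the minimal primes of $T$, so $e(N)=2$.

\begin{cor}\label{bass}
For general $s$, the inequality
\begin{equation}\label{small}
\dim_k\Ext_T^{d-1}(k,N)\le2^{d-2}
\end{equation}
implies that $d=3$ and $\Omega^2_Tk\cong N\oplus N$.
\end{cor}

\begin{proof}
Put $n=d-1$ and $X_0=\Omega_T^nk$. Let $\X$ be an $n$-th syzygy of the $\mathcal T$-module $\mathcal T/\m\mathcal T=k[u]$. By Lemma~\ref{general}(i), the defining exact sequence stays exact modulo $\pi$ for general $\lambda$. So $X$ is the direct sum of $X_0$ and a free module, and Proposition~\ref{rigid} applies.

Let $\psi\in\Hom_T(X_0,T)$, and extend it by zero to $X$. Its image lies in $\m T$, since $X_0$ has no free summand. Applying $\psi$ to the identity of Proposition~\ref{rigid} gives
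\[
\psi(y)\,s_i=\sum_j\psi(\xi_j)\,\alpha_j(y)\qquad\text{in }N.
\]
The $s_i$ generate $N$. Hence every map $X_0\to N$ which factors through a free $T$-module lies in $\m H$, where $H=\Hom_T(X_0,N)$. It follows that $H/\m H$ is a quotient of $\Ext^n_T(k,N)$, and so
\begin{equation}\label{muH}
\mu(H)\le\dim_k\Ext^n_T(k,N).
\end{equation}

Assume \eqref{small}. Then there is a surjection $T^{2^{n-1}}\to H$. It is bijective at the minimal primes of $T$, where $H$ is free of rank $2^{n-1}$. So it is bijective. Since $X_0$ is locally free on the punctured spectrum, $N$ is invertible there. The evaluation map
\[
X_0\lxr\Hom_T(H,N)\cong N^{2^{n-1}}
\]
is therefore bijective on the punctured spectrum. Both sides have depth at least two, so it is bijective. In particular $N\in\CM(T)$. Now \eqref{muH} and \eqref{bounds} give $2^{n-1}\le e(N)=2$, whence $n=2$.
\end{proof}

It remains to verify \eqref{small}. For $d=4$ we use Proposition~\ref{rigid} once more, this time for hyperplane sections.

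\begin{lem}\label{four}
If $d=4$, then \eqref{small} holds for general $s$.
\end{lem}

\begin{proof}
Fix $s$ as in Corollary~\ref{elephant}, and put $M=\Hom_T(N,T)$. Let $x\in\m$ be general. Then $T'=T/xT$ is a hypersurface of dimension two and multiplicity two; denote its maximal ideal by $\n$. By Theorem~\ref{HL}, the ring $R$ is regular at all non-maximal primes containing $x$. So $\omega\otimes_RT'$ is invertible on the punctured spectrum of $T'$.

Put $N'=\Hom_R(\omega,T')$ and $M'=\Hom_{T'}(N',T')$. These are maximal Cohen-Macaulay $T'$-modules of multiplicity two. Since $N$ and $M$ have depth at least two, there are natural inclusions of finite colength
\[
N/xN\subset N',\qquad M/xM\subset M'.
\]

We claim that these colengths are equal. They are the lengths of the kernels of $x$ on $H^2_\m(N)$ and on $H^2_\m(M)$, respectively. Take an exact sequence $0\to Y\to F\to M\to0$ with $F$ free over $T$, so that $Y\in\CM(T)$. Dualising into $T$ gives an exact sequence
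\[
0\lxr N\lxr\Hom_T(F,T)\lxr\Hom_T(Y,T)\lxr\Ext^1_T(M,T)\lxr0.
\]
The middle terms have depth three. The last term has finite length, because $M$ is maximal Cohen-Macaulay on the punctured spectrum. Hence $H^2_\m(N)\cong\Ext^1_T(M,T)$, which is the Matlis dual of $H^2_\m(M)$. On a module of finite length, the kernel and the cokernel of $x$ have the same length. The claim follows.

Let $U\subset M/xM$ be the image of the evaluation map $\omega\to M'$. Apply Proposition~\ref{rigid} with $L=R$, with generators $x_i$ of $\m$ in place of the $s_i$, and with $\X=\omega[u]/(\sum_i u_ix_i)\omega[u]$. For general $x$, it expresses multiplication by $x_i$ on $\omega/x\omega$ as $\sum_j\alpha_j(-)\xi_j$, where $\alpha_j\colon\omega/x\omega\to R/xR$. Taking traces on the punctured spectrum of $T'$, we get $x_i=\sum_j\alpha_j(\xi_j)$ in $T'$. Hence
\begin{equation}\label{trace}
\n\subset U(N'):=\sum_{\phi\in U}\phi(N').
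\end{equation}

Suppose first that $N'$ is not free. Then $M'(N')\subset\n$, and both $N'$ and $M'$ have two generators. If $U\ne M'$, then $U\subset T'\phi+\n M'$ for some $\phi\in M'$, and \eqref{trace} gives $\n=\phi(N')+\n^2$. This contradicts $\edim T'=3$. So $U=M'$, and the claim gives $N/xN=N'$.

Suppose next that $N'$ is free. Then \eqref{trace} shows that $U$ has colength at most one in $M'$. By the claim, $N/xN$ is isomorphic to $T'$ or to $\n$.

Finally, $\Ext^3_T(k,N)\cong\Ext^2_{T'}(k,N/xN)$. If $N/xN=N'$, this space has dimension at most two by \eqref{bounds}. If $N/xN\cong\n$, the exact sequence
\[
\Ext^1_{T'}(k,k)\lxr\Ext^2_{T'}(k,\n)\lxr\Ext^2_{T'}(k,T')
\]
shows that it has dimension at most $3+1=4$.
\end{proof}

\begin{thm}\label{main}
Let $R$ be a non-Gorenstein ring of dimension $d\ge3$ with few Cohen-Macaulay modules. Then $d=3$, and $\Omega^2_Tk\cong N\oplus N$ for general $s$.
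\end{thm}

\begin{proof}
By Corollary~\ref{bass}, it suffices to prove \eqref{small}. We use induction on $d$. For $d=3$ we have $N\in\CM(T)$, and \eqref{bounds} applies. The case $d=4$ is Lemma~\ref{four}.

Let $d\ge5$. If $\p\ne\m$ is a singular prime, then $R_\p$ has few Cohen-Macaulay modules and dimension $d-1\ge4$. By induction it is Gorenstein. Thus $N$ is invertible on the punctured spectrum of $T$.

By Grothendieck's theorem \cite[Expos\'e~XI, 3.13]{SGA2}, every invertible sheaf on the punctured spectrum of a local complete intersection of dimension at least four is trivial. We apply this to the completion of $T$. Since $N$ has depth at least two, we obtain $N\cong T$. So the left-hand side of \eqref{small} is $1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $R$ has few Cohen-Macaulay modules, the result follows from Theorem~\ref{main} and Corollary~\ref{elephant}. This covers (ii).

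In case (i) we may assume that $R$ is complete. Indeed, finite type ascends to the completion, by Leuschke-Wiegand for excellent rings (see \cite[Chapter~10]{LW}) and by Dey-Kimura-Liu-Otake \cite{DKLO} in general. Only the case of a finite residue field is then left, and we recall the standard ascent argument.

Let $R'$ be the completion of the strict henselisation of $R$. The map $R\to R'$ is regular and $\m R'$ is the maximal ideal. So $R'$ is a Cohen-Macaulay isolated singularity with infinite residue field, and it has the same dimension, embedding dimension and multiplicity as $R$. It suffices to show that $R'$ is of finite type.

Every $Y\in\CM(R')$ is locally free on the punctured spectrum. By \cite[Section~2]{Tak}, it is therefore a summand of a $d$-th syzygy of a module of finite length. Such a module has the form $R'\otimes_{R_1}M$, where $R_1$ is a finite \'etale local $R$-algebra and $M$ has finite length. By separability, it is a summand of $R'\otimes_RM$. Hence, up to free summands, $Y$ is a summand of $R'\otimes_R\Omega^d_RM$. By the Krull-Schmidt theorem, $R'$ is of finite type.
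\end{proof}

\section{Dimension three}\label{three}

In this section, $R$ satisfies the assumptions of Theorem~B and is not Gorenstein. We fix a general $s$, with $T$ and $N$ as in Theorem~\ref{main}. Put $r=\mu(\omega)\ge2$, $G=\gr R$ and $Z=\Proj G$. By Theorem~\ref{key}(i), the ring $G$ is Cohen-Macaulay with Hilbert series $(1+rz)/(1-z)^3$. So $Z$ is a non-degenerate two-dimensional subscheme of degree $r+1$ in $\mathbb P^{r+2}_k$.

\subsection{The Tangent Cone}

\begin{lem}\label{conic}
The curve $\Delta=\Proj(\gr T)\subset Z$ is a smooth conic.
\end{lem}

\begin{proof}
Write $T=Q/(f)$ with $(Q,\n)$ regular of dimension three. Since $\Omega^2_Tk\cong N\oplus N$, we have $N=\Coker\phi$ for a $2\times2$ matrix $\phi$ over $\n$, and $\det\phi=f$ up to a unit. The entries of a minimal presentation of $\Omega^2_Tk$ generate $\n T$, by subsection~\ref{mult}. So the entries of $\phi$ generate $\n$.

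The linear parts of the four entries thus satisfy a single relation, whose coefficient matrix has rank two or one. After row and column operations, the linear part of $\phi$ is accordingly
\[
\begin{pmatrix}a&b\\b&c\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}a&b\\0&c\end{pmatrix},
\]
where $a,b,c$ is a basis of $\n/\n^2$. In the first case $\Delta$ is the smooth conic $ac=b^2$.

We exclude the second case. The determinant of $\Omega^2_Tk$ is trivial on the punctured spectrum, hence so is $N\otimes N$. Thus $N\cong\Hom_T(N,T)\cong\Coker\phi^{\mathsf T}$. Consider the linear forms which annihilate a non-zero element of degree zero in the associated graded module. For $\Coker\phi$ these are the multiples of $a$, while for $\Coker\phi^{\mathsf T}$ they are the multiples of $c$. This is a contradiction.
\end{proof}

\begin{prop}\label{smooth}
$Z$ is the Veronese surface or a smooth rational normal scroll.
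\end{prop}

\begin{proof}
Let $\q$ be a minimal reduction of $\m$. Since $\m^2=\q\m$, we have $\q\omega\cap\m^{j+1}\omega=\q\m^j\omega$ for all $j\ge0$. By the Valabrega-Valla criterion, the initial forms of generators of $\q$ are a regular sequence on $\gr\omega$, with quotient $\gr(\omega/\q\omega)$. This quotient has Hilbert series $r+z$ and a simple socle. Hence $\gr\omega\cong\omega_G(2)$.

Let $I$ be the kernel of $G\to\gr T$. It is generated in degrees one and two, and $s\omega\cap\m^2=\m s\omega$. So $s$ induces a surjection $(\gr\omega)(-1)\to I$. Both modules have Hilbert series $z(r+z)/(1-z)^3$, whence $I\cong\omega_G(1)$. In other words, the ideal sheaf of $\Delta$ satisfies
\begin{equation}\label{adjoint}
\mathcal I_\Delta\cong\omega_Z(1).
\end{equation}
The local ring of $Z$ at the generic point of $\Delta$ has dimension one, and its maximal ideal is a canonical module. It is therefore a discrete valuation ring. So $\Delta$ lies on a unique irreducible component $Z_1$ of $Z$, and $Z$ is reduced at the generic point of $Z_1$. We give $Z_1$ its reduced structure.

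Let $\Gamma\supset\Gamma_1$ be the sections of $Z\supset Z_1$ by a general hyperplane. Then $\Gamma$ is a connected Cohen-Macaulay curve, and $\Gamma_1$ is integral by Bertini's theorem. By \eqref{adjoint}, we have $\omega_\Gamma\cong\OO_\Gamma(-p-q)$, where $p,q\in\Gamma_1$ are regular points of $\Gamma$.

Let $\mathcal J$ be the ideal of $\Gamma_1$ in $\Gamma$, and let $\mathcal A$ be its annihilator. Then $\omega_{\Gamma_1}\cong\mathcal A\otimes\omega_\Gamma$. The natural map $\mathcal A\to\OO_{\Gamma_1}$ is generically bijective, and it is injective because $\mathcal A$ is torsion-free on $\Gamma_1$. If $p_a\ge0$ is the arithmetic genus of $\Gamma_1$, we obtain
\[
p_a-1=\chi(\omega_{\Gamma_1})\le\chi(\OO_{\Gamma_1}(-p-q))=-1-p_a.
\]
Equality must hold, so $\mathcal A+\mathcal J=\OO_\Gamma$. Thus $\Gamma_1$ is open and closed in $\Gamma$, and $\Gamma=\Gamma_1$. Consequently $Z$ is irreducible and generically reduced. Being Cohen-Macaulay, it is integral.

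By del Pezzo's classification of surfaces of minimal degree \cite{EHa}, $Z$ is the Veronese surface, a smooth scroll, or the cone over a rational normal curve of degree $r+1\ge3$. Projection from the vertex shows that such a cone contains no smooth conic.
\end{proof}

\subsection{Lifting to the Blow-up}
Let $W$ be the blow-up of $\m$. Then $Z\subset W$ is the exceptional divisor, with ideal sheaf $\OO_W(1)$.

Let $\E$ be a vector bundle on $Z$. The obstructions to lifting $\E$ through the successive thickenings of $Z$ lie in the groups $H^2(Z,\mathcal End(\E)(n))$ for $n\ge1$. If these vanish, Grothendieck's existence theorem gives a bundle $\widetilde\E$ on $W$ which restricts to $\E$. The lift is unique if the corresponding groups $H^1$ vanish.

Suppose further that $H^1(Z,\E(n))=0$ for all $n\ge0$. Serre vanishing and descending induction give $H^1(W,\widetilde\E(n))=0$ for $n\ge0$. Hence the modules $Y_n=H^0(W,\widetilde\E(n))$ form an $\m$-stable filtration of $Y_0$ with
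\begin{equation}\label{lift}
Y_n/Y_{n+1}\cong H^0(Z,\E(n)).
\end{equation}

\begin{prop}\label{cubic}
If $Z$ is a scroll, then it has degree three.
\end{prop}

\begin{proof}
Write $Z=\mathbb P(\OO(a)\oplus\OO(b))$ with $a,b\ge1$, and suppose that $\delta=a+b\ge4$. Let $H$ be the hyperplane class and $F$ the class of a fibre. Consider the extensions
\[
0\lxr\OO_Z(H-F)\lxr\E\lxr\OO_Z((\delta-1)F)\lxr0.
\]
They are classified by $H^1(\mathbb P^1,\OO(-a)\oplus\OO(-b))$, which has dimension $\delta-2\ge2$. There is no non-zero map from the first term to the last. So non-proportional classes give non-isomorphic bundles, and we obtain $|k|$ isomorphism classes.

For both end terms, the twists by $-H$ and $-2H$ have no cohomology. Hence $\E$ is an Ulrich bundle. By \cite[Proposition~2.1]{ES}, we have $H^1(Z,\E(n))=0$ for all $n$, and $\bigoplus_{n\ge0}H^0(Z,\E(n))$ is a maximal Cohen-Macaulay $G$-module generated in degree zero.

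For $n\ge1$, the bundle $\mathcal End(\E)(n)$ is filtered by line bundles of non-negative degree on the fibres, so its $H^2$ vanishes. Thus $\E$ lifts to $W$. By \eqref{lift} and generation in degree zero, $Y_n=\m^nY_0$ for all $n$. Therefore
\[
\gr Y_0\cong\bigoplus_{n\ge0}H^0(Z,\E(n)).
\]
So $Y_0$ is a maximal Cohen-Macaulay $R$-module of rank two, and it determines $\E$. This is impossible, since $R$ has fewer than $|k|$ isomorphism classes of such modules.
\end{proof}

\begin{proof}[Proof of Theorem B]
The Gorenstein case is Corollary~\ref{elephant}. Otherwise, $Z$ is the smooth cubic scroll or the Veronese surface, by Propositions~\ref{smooth} and~\ref{cubic}.

Suppose that $Z$ is the cubic scroll. Then $r=2$ and $\edim R=5$. By the Hilbert-Burch theorem, $R=Q/I_2(\Phi)$, where $(Q,\n)$ is a complete regular local ring of dimension five and $\Phi=(a_{ij})$ is a $2\times3$ matrix over $\n$.

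The quadratic parts of the minors span the quadrics containing $Z$. So the linear part of $\Phi$ is a Hilbert-Burch matrix of $G$. After row and column operations, it is the matrix in \eqref{two} for some basis of $\n/\n^2$. Hence the $a_{ij}$ generate $\n$, and $a_{21}-a_{12}\in\n^2$. We can write the latter condition as
\[
\operatorname{tr}(\Theta\Phi^{\mathsf T})=0,\qquad\text{where}\quad
\Theta\equiv\Theta_0=\begin{pmatrix}0&-1&0\\1&0&0\end{pmatrix}\pmod\n.
\]
Since $\Theta_0$ has rank two modulo $\n$, there is $g\in\mathrm{GL}_3(Q)$ with $\Theta=\Theta_0g$. Replacing $\Phi$ by $\Phi g^{\mathsf T}$, we achieve $a_{21}=a_{12}$. This gives (ii).

Suppose that $Z\cong\mathbb P^2$ is the Veronese surface. Then $H^i(Z,\OO_Z(n))=0$ for $i,n\ge1$. So $\OO_{\mathbb P^2}(1)$ lifts to a line bundle $\mathcal L$ on $W$, and $\mathcal L^2\cong\OO_W(1)$ by uniqueness of lifts. The inclusion $\mathcal L^2\subset\OO_W$ makes
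\[
S=H^0(W,\OO_W\oplus\mathcal L)=R\oplus H^0(W,\mathcal L)
\]
a finite $\mathbb Z/2$-graded $R$-algebra. Filter $S$ by the ideals $H^0(\mathcal L^j)\oplus H^0(\mathcal L^{j+1})$ for $j\ge0$. By \eqref{lift}, the associated graded ring is $\bigoplus_jH^0(\mathbb P^2,\OO(j))=k[x,y,z]$. So $S$ is local of dimension three, and its maximal ideal is generated by three odd elements. This gives (iii).

If $R$ contains a field, it has a coefficient field. We may then take $Q=k[[x_1,\dots,x_5]]$ in the first case, and $S=k[[x,y,z]]$ in the second.
\end{proof}

\section{The classification}\label{classification}

In this section, $k$ is algebraically closed of characteristic zero, and $R$ is a complete Cohen-Macaulay local $k$-algebra with residue field $k$ and dimension $d\ge3$. We regard $R$ as an order over a Noether normalisation. Consider the hypersurfaces
\[
k[[x,y,z_2,\dots,z_d]]/(g+z_2^2+\dots+z_d^2),
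\]
where $g$ is one of the following polynomials:
\begin{gather*}
A_n\colon x^2+y^{n+1}\ (n\ge1),\qquad D_n\colon x^2y+y^{n-1}\ (n\ge4),\\
E_6\colon x^3+y^4,\qquad E_7\colon x^3+xy^3,\qquad E_8\colon x^3+y^5,\\
A_\infty\colon x^2,\qquad D_\infty\colon x^2y.
\end{gather*}

\begin{cor}\label{finite}
The following statements are equivalent:
\begin{enumerate}
\item $R$ is of finite Cohen-Macaulay type.
\item Each accessible big Cohen-Macaulay $R$-module, in the sense of \cite{PR}, decomposes as a direct sum of finitely generated modules.
\item $R$ is regular, or a hypersurface of type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$, or one of the two rings \eqref{two}.
\end{enumerate}
\end{cor}

\begin{proof}
(i)$\Longleftrightarrow$(ii): This is the main theorem of \cite{PR}.

(i)$\Longleftrightarrow$(iii): Combine Theorems~A and~B with the theorem recalled in the introduction.
\end{proof}

\begin{cor}\label{countable}
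Assume that $k$ is uncountable. The following statements are equivalent:
\begin{enumerate}
\item $R$ is of countable but not of finite Cohen-Macaulay type.
\item $R$ is a hypersurface of type $A_\infty$ or $D_\infty$.
\end{enumerate}
In particular, if $R$ is an isolated singularity of countable type, then it is of finite type.
\end{cor}

\begin{proof}
The rings \eqref{two} are of finite type. So by Theorems~A and~B, a ring as in (i) is a hypersurface. The hypersurfaces of countably infinite type are exactly $A_\infty$ and $D_\infty$, by \cite{BGS} and \cite[Chapter~14]{LW}. Both have a one-dimensional singular locus.
\end{proof}

The Auslander-Reiten quivers of the rings in Corollary~\ref{finite}(iii) are known, see \cite{AR,LW}. So the problem raised in \cite{PR} is settled for commutative orders over $k$. Commutativity enters our proof through the blow-up and through the anticanonical divisor, which suggests the following question.

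\begin{Problem}
Let $\Lambda$ be a representation-finite Cohen-Macaulay order over a complete regular local ring of dimension at least four. If $\Lambda$ is local, but not necessarily commutative, must it be a Gorenstein order?
\end{Problem}

\end{document}
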